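\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\interior}{\operatorname{int}}
\renewcommand{\epsilon}{\varepsilon}

\title[On Efimov's theorem for hypersurfaces]{On Efimov's theorem for properly immersed hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

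\begin{document}

\begin{abstract}
By Efimov's theorem, the Gaussian curvature of a complete surface in $\R^3$
has no negative upper bound. Reilly and Yau asked whether the same is true of
the Ricci curvature of a complete hypersurface in $\R^{n+1}$. Smyth and Xavier
confirmed this in 1987 for $n=3$, and for $n\ge4$ under a restriction on the
sectional curvature. We answer the question for properly immersed
hypersurfaces of dimension $n=4$, with no further condition on curvature or
topology. The main step is valid in every dimension: a properly immersed
hypersurface whose curvature operator has all its eigenvalues bounded away
from zero is compact and convex. We also construct periodic hypersurfaces of
negative scalar curvature in all dimensions $n\ge3$, which answers a question
of Fontenele.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper is concerned with hypersurfaces of Euclidean space whose curvature
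is negative and stays away from zero. For surfaces, the basic result is due to
Efimov \cite{Efimov64}, who extended Hilbert's theorem on the hyperbolic plane
by showing that no complete surface in $\R^3$ has Gaussian curvature
$K\le -c<0$. A detailed exposition may be found in \cite{KlotzMilnor}, and
versions in which the hypothesis is imposed only outside a compact set are
given in \cite{GMT,Mendonca}. Efimov's proof takes place in the spherical
image. If the metric of the sphere is pulled back by the Gauss map, one obtains
an incomplete surface, and the hard part is to show that this surface has no
concave boundary point. It follows that the Gauss map is injective. The area is
then finite, which is impossible.

A hypersurface of dimension $n\ge3$ cannot have negative sectional curvature,
but it can have negative Ricci curvature. This led Reilly and Yau to ask
whether the inequality
\begin{equation}
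\Ric\le -c<0
\label{eq:ricci}
\end{equation}
is impossible on a complete hypersurface of $\R^{n+1}$ (see
\cite{Yau,SmythXavier,Fontenele}). For entire graphs, this follows from work of
Chern \cite{Chern}, which was sharpened by Fontenele \cite{Fontenele}. Smyth
and Xavier \cite{SmythXavier} proved it for $n=3$, and for $n\ge4$ provided that
the sectional curvature omits some real value. To our knowledge, the problem
has remained open for $n=4$, even for hypersurfaces which are closed subsets
of $\R^5$.

The reason for the break at $n=4$ is algebraic. The method of
\cite{SmythXavier} applies if the principal curvatures of one fixed sign are
bounded away from zero, and \eqref{eq:ricci} guarantees this for $n=3$. If there
are two principal curvatures of each sign, however, then \eqref{eq:ricci} allows
a positive one to be small at some places and a negative one at others. This is
the very difficulty that Efimov had to overcome for surfaces, and his solution
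depends on the topology of the plane.

Our approach has a parallel in the treatment of hyperbolic nets by
Huhnen-Venedey and Schief \cite{HVS}. These nets consist of hyperboloid patches
that are joined along asymptotic lines. Two adjacent patches may bend quite
differently across their common line, but their tangent planes turn along it at
the same rate. By the Lelieuvre formulae, this rate depends on $K$ only. The
higher-dimensional theory of \cite{HVS} is obtained by imposing the resulting
rule of propagation on every 2-dimensional layer of a lattice. We use no
theorem of \cite{HVS}, but our proof has two similar features. Information is propagated only
at asymptotic directions, where the uncontrolled transversal bending drops out,
and this is done on 2-dimensional layers of the spherical image. A layer need
not be negatively curved, so that Efimov's lemma on concave boundary points does
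not apply to it. We replace that lemma by an estimate in which the sign of the
curvature plays no role. The passage from there to convexity and finite volume
follows Efimov's plan.

\paragraph{Outline and results.}
In Section~\ref{sec:support}, a hypersurface is described by its support
function on the many-sheeted cone over its spherical image.
Section~\ref{sec:layers} deals with a single layer. We show that the gradient
of a function of two variables with bounded Hessian determinant remains bounded
as one approaches a concave boundary point along the normal. In
Section~\ref{sec:efimov}, the layers are combined. We first prove that a
connected properly immersed hypersurface of any dimension $n\ge2$ whose
principal curvatures satisfy
\begin{equation}
|\lambda_i\lambda_j|\ge c>0,\qquad i\ne j,
\label{eq:operator}
\end{equation}
is compact and convex (Theorem~\ref{thm:operator}). The products in
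\eqref{eq:operator} are the eigenvalues of the curvature operator, so that this
condition is intrinsic. We then deduce our main result: \emph{no properly
immersed hypersurface of $\R^5$ satisfies \eqref{eq:ricci}}
(Theorem~\ref{thm:ricci}).

The Ricci curvature cannot be replaced by the scalar curvature, as Okayasu
\cite{Okayasu} showed by an example in $\R^4$. Since that example has unbounded
second fundamental form, Fontenele \cite{Fontenele} asked whether a complete
hypersurface can have bounded mean curvature and scalar curvature at most a
negative constant. We show that this is possible for every $n\ge3$
(Theorem~\ref{thm:scalar}).

We do not solve the problem of Reilly and Yau in full. Properness can be
weakened (Definition~\ref{def:proper}), but our proof does not cover all
complete immersions of dimension four, nor does it settle \eqref{eq:ricci} for
$n\ge5$. Both limitations are discussed in Section~\ref{sec:perspectives}.

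\section{Support functions}
\label{sec:support}

In this section, we introduce the description of a hypersurface that is used
in the remainder of the paper.

\paragraph{Notation.}
Manifolds are connected and without boundary, and immersions are of class
$C^\infty$. A hypersurface is an immersion $f:M^n\to\R^{n+1}$, $n\ge2$. If $M$
is orientable, then $\nu:M\to S^n$ denotes the Gauss map. The principal
curvatures $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $-d\nu$, and
$H=\lambda_1+\dots+\lambda_n$. By the Gauss equation, the eigenvalues of the
Ricci tensor are
\begin{equation}
\lambda_i(H-\lambda_i),\qquad i=1,\dots,n.
\label{eq:gauss}
\end{equation}
A curve $[0,1)\to M$ is \emph{divergent} if it eventually stays outside any
given compact set.

\subsection{Properness}

An immersion is proper if preimages of compact sets are compact. We need only
the following consequence of this property.

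\begin{definition}[Spherically proper hypersurface]
A hypersurface $f$ is called \emph{spherically proper} if it is complete and
$f$ is unbounded on every divergent curve whose spherical image has finite
length.
\label{def:proper}
\end{definition}

Every properly immersed hypersurface is spherically proper. The definition does
not depend on the local choice of normal, and the property passes to the
orientable double cover.

\subsection{Support structures}

Let $N:W\to\R^m$ be a local diffeomorphism. A \emph{section} over a set
$E\subset\R^m$ is a continuous map $\sigma:E\to W$ with
$N\circ\sigma=\mathrm{id}$. We repeatedly use two elementary facts. Two sections
over a connected set coincide if they agree at one point. A section over a
compact set $E$ extends to a neighbourhood of $E$, because a local
diffeomorphism which is injective on a compact set is injective near that set.
A \emph{segment} in $W$ is a curve $\gamma$ for which $N\circ\gamma$ is an affine
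function of the parameter.

\begin{definition}[Support structure]
Let $O\subset\R^m$, $m\ge2$, be open. A \emph{support structure} over $O$
consists of a manifold $W$, a local diffeomorphism $N:W\to O$, and smooth maps
$X:W\to\R^m$ and $h:W\to\R$ with $dh=\langle X,dN\rangle$, subject to the
following conditions.
\begin{enumerate}[i)]
\item There is a continuous function $b$ on $O$ such that the Hessian
$R=dX\circ(dN)^{-1}$ of $h$ satisfies
\[
\bigl|\langle Re,e\rangle\langle Re',e'\rangle-\langle Re,e'\rangle^2\bigr|
\le b\circ N
\]
for all orthonormal $e,e'\in\R^m$.
\item If $\gamma:[0,1)\to W$ is a segment such that $N\circ\gamma$ converges in
$O$ and $X\circ\gamma$ is bounded, then $\gamma$ converges in $W$.
\end{enumerate}
\label{def:support}
\end{definition}

For a section $\sigma$ over an open set, $X\circ\sigma$ is the gradient of
$h\circ\sigma$. We call the restriction of $h\circ\sigma$ to an affine 2-plane
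a \emph{layer}. Thus, condition i) bounds the Hessian determinants of all
layers.

\begin{lemma}
Let $f:M^n\to\R^{n+1}$ be orientable and spherically proper, and assume
\eqref{eq:operator}. Then
\[
W=M\times(0,\infty),\qquad N(a,t)=t\,\nu(a),\qquad X(a,t)=f(a),\qquad
h=\langle X,N\rangle
\]
define a support structure over $O=\R^{n+1}\setminus\{0\}$.
\label{lem:structure}
\end{lemma}

\begin{proof}
No principal curvature vanishes, so that $N$ is a local diffeomorphism. Since
$\langle dX,N\rangle=0$, we have $dh=\langle X,dN\rangle$. The eigenvalues of
$R$ are $0$ and the numbers $-1/(t\lambda_i)$. The expression in i) is
$|\langle(\Lambda^2R)(e\wedge e'),e\wedge e'\rangle|$, which is at most
$1/(c|N|^2)$ by \eqref{eq:operator}.

Let $\gamma$ be as in ii). Its projection to $M$ has a spherical image of finite
length, and $f$ is bounded on it. Hence the projection is not divergent, and
$\gamma$ has an accumulation point $w\in W$ as the parameter tends to $1$. Let
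$\sigma$ be the section through $w$ over a small ball centred at $N(w)$. The
curve $N\circ\gamma$ eventually stays in this ball, and $\gamma$ agrees with
$\sigma\circ N\circ\gamma$ at parameters arbitrarily close to $1$. By uniqueness
of lifts, the two curves eventually coincide, so that $\gamma$ converges to $w$.
\end{proof}

\section{Two-dimensional layers}
\label{sec:layers}

Throughout this section, $h$ is a smooth function of two variables $(x,y)$, and
we write
\[
p=h_x,\qquad q=h_y .
\]
The Hessian determinant of $h$ is assumed to be bounded, but it may vanish or
change sign. No bound on individual second derivatives is available.

\subsection{Propagation at asymptotic directions}

If a direction $e$ is asymptotic at some point, that is, $D^2h(e,e)=0$, then the
determinant controls the mixed derivative there, however large the second
derivative across $e$ may be. Such points are produced by maximizing the
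derivative of $h$ in the direction $e$.

\begin{lemma}
Let $h$ be smooth near a compact set $C\subset\R^2$, with $|\det D^2h|\le1$ on
$C$, and let $P=(x_0,y_0)$ be an interior point of $C$. For $s\in\R$, put
\[
\tau=p+sq,\qquad \eta=(y-y_0)-s(x-x_0).
\]
Then there exists $P'\in\partial C$ such that
\[
\eta(P')\ge0\qquad\text{and}\qquad\tau(P)\le\tau(P')+2\eta(P').
\]
The same statement holds with $-\tau$ in place of $\tau$.
\label{lem:sweep}
\end{lemma}

\begin{proof}
Let $P'$ maximize $\tau+2\eta$ on $C\cap\{\eta\ge0\}$. Since $\eta(P)=0$, it
suffices to show that $P'\in\partial C$. Suppose that $P'$ is interior to $C$,
and put $e=(1,s)$. The function $\eta$ is constant in the direction $e$, so that
$D^2h(e,e)=\partial_e\tau=0$ at $P'$. The basis $e,(0,1)$ has determinant one.
Therefore, at $P'$,
\[
\det D^2h=D^2h(e,e)\,h_{yy}-\tau_y^2=-\tau_y^2 .
\]
It follows that $|\tau_y|\le1$ and $(\tau+2\eta)_y\ge1$. A small upward
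displacement of $P'$ remains in $C\cap\{\eta\ge0\}$ and increases $\tau+2\eta$,
which is a contradiction. The last assertion follows on replacing $h$ by $-h$.
\end{proof}

\subsection{From three sides of a square to its centre}

If $\tau$ is known for two values of $s$, then so is $q$. In order to exploit
this, we apply Lemma~\ref{lem:sweep} to a region cut off by a curve along which
the gradient varies little.

\begin{lemma}
Let $h$ be smooth near $Q=[-1,1]^2$, with $|\det D^2h|\le1$ on $Q$, and let
$\Gamma$ be the union of the left, right and top sides of $Q$. Then
\[
|q(0)|\le\max_\Gamma|q|+19 .
\]
\label{lem:square}
\end{lemma}

\begin{remark}
It is essential that the maximum appears with the factor one and that $p$ does
not appear at all, since the estimate is going to be iterated an unbounded
number of times.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:square}]
Put $\mu=\max_\Gamma q$. Since $h$ may be replaced by $-h$, it suffices to prove
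$q(0)\le\mu+19$, and we may assume that $q(0)>\mu+1$. The coarea formula gives
\[
\int_\mu^{\mu+1}\Bigl(\int_{Q\cap\{q=k\}}|dp|\Bigr)dk
\le\int_Q|\det D^2h|\le4 .
\]
By Sard's theorem, there is a $k\in(\mu,\mu+1)$ for which the inner integral is
at most $4$, and which is a regular value both of $q$ and of its restriction to
the bottom side of $Q$. The set $Q\cap\{q=k\}$ misses $\Gamma$. It consists of
finitely many disjoint circles and arcs, the latter ending transversally on the
bottom side.

Each of these components divides $Q$ into two parts. A transversal path from
$0$ to $\Gamma$ crosses the level set an odd number of times, and therefore
crosses some component $\gamma$ an odd number of times. Since $\Gamma$ is
connected, $\gamma$ separates $0$ from $\Gamma$. Let $C$ be the closure of the
part that contains $0$. Then $\partial C$ is contained in the union of $\gamma$
and the bottom side. On $\gamma$, we have $q=k$, and any two values of $p$ differ
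by at most $4$.

We apply Lemma~\ref{lem:sweep} with $P=0$, first to $\tau$ with $s=\frac12$ and
then to $-\tau$ with $s=0$. In both cases, $\eta$ is negative on the bottom side.
Hence we obtain points $P',P''\in\gamma$ with
\[
p(0)+\tfrac12q(0)\le p(P')+\tfrac12k+3,\qquad -p(0)\le-p(P'')+2 .
\]
Addition yields $\frac12q(0)\le\frac12k+9$, and hence $q(0)\le\mu+19$.
\end{proof}

\subsection{Concave boundary points}

Near a parabola, the natural cells at height $t$ are parallelograms of width
$\sqrt t$ and height $t$. Lemma~\ref{lem:square} allows us to move away from the
parabola through a chain of such cells at a summable cost.

\begin{proposition}
Let $\kappa>0$, let $U$ be a neighbourhood of $0\in\R^2$, and let $h$ be smooth
on $D=U\cap\{y>-\kappa x^2\}$. If $\det D^2h$ is bounded on $D$, then
$\nabla h(0,t)$ remains bounded as $t\searrow0$.
\label{prop:concave}
\end{proposition}

\begin{proof}
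After multiplying $x$ and $h$ by constants, we may assume that $\kappa=1$ and
$|\det D^2h|\le1$. Put $G=y+x^2$, and choose $t_*>0$ so small that
\[
D_*=\bigl\{|x|\le6\sqrt{t_*},\ 0<G\le\tfrac52t_*\bigr\}\subset D .
\]

We first consider $q$. For a point $P=(x_0,y_0)$ with $G(P)=t>0$, define the
affine map
\[
\phi(u,v)=\bigl(x_0+\sqrt t\,u,\ y_0-2x_0\sqrt t\,u+\tfrac12tv\bigr).
\]
Its determinant is $\frac12t^{3/2}$, and $G\circ\phi=t(1+u^2+\frac12v)$. Thus,
$\frac12t\le G\le\frac52t$ on $\phi(Q)$, and $G\ge\frac32t$ on $\phi(\Gamma)$. If
$\phi(Q)\subset D$, then the function $\tilde h=2t^{-3/2}\,h\circ\phi$ satisfies
\[
|\det D^2\tilde h|\le1,\qquad \tilde h_v=t^{-1/2}\,q\circ\phi .
\]
Consequently, Lemma~\ref{lem:square} provides a point $P'\in\phi(\Gamma)$ with
\begin{equation}
\tfrac32t\le G(P')\le\tfrac52t,\qquad |q(P)|\le|q(P')|+19\sqrt t .
\label{eq:step}
\end{equation}

Start with $P_0=(0,t)$, $0<t<t_*$, and put $P_{j+1}=P_j'$ for as long as
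$t_j=G(P_j)<t_*$. The $t_j$ grow geometrically, so that the sum over these
indices satisfies
\[
\sum_j\sqrt{t_j}\le\frac{\sqrt{t_*}}{1-\sqrt{2/3}}<6\sqrt{t_*} .
\]
On the cell centred at $P_j$, we have $|x|\le\sqrt{t_0}+\dots+\sqrt{t_j}$. Hence,
inductively, all cells lie in $D_*$ and the process is well defined. It
terminates in the compact set $E=D_*\cap\{G\ge t_*\}$. Summing the inequalities
\eqref{eq:step}, we arrive at the bound
\[
|q(0,t)|\le\max_E|q|+114\sqrt{t_*},
\]
which is independent of $t$.

As for $p$, we apply Lemma~\ref{lem:sweep} to $\pm\tau$ with $s=0$, $P=(0,t)$ and
$C=[-\sqrt{t_*},\sqrt{t_*}]\times[\frac12t,t_*]$. The points of $\partial C$ with
$y\ge t$ lie in $E$. Therefore, $|p(0,t)|\le\max_E|p|+2t_*$.
\end{proof}

\section{Efimov's theorem in higher dimensions}
\label{sec:efimov}

We now return to support structures of arbitrary dimension. The first step is
to show that a boundary point is excluded as soon as it is concave in a single
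direction.

\subsection{Combining the layers}

In this subsection, $(W,N,X,h)$ is a support structure over $O\subset\R^m$.

\begin{lemma}[Extension of sections]
Let $G$ be a smooth function on an open neighbourhood $U$ of $z\in O$, with
$G(z)=0$ and $dG(z)\ne0$. Suppose that
\begin{equation}
D^2G(z)(e,e)>0\qquad\text{for some }e\in\ker dG(z).
\label{eq:concave}
\end{equation}
Then every section $\sigma$ over $U\cap\{G>0\}$ has a limit in $W$ at $z$.
\label{lem:extension}
\end{lemma}

\begin{proof}
Let $e_0$ be the unit vector in the direction of $\nabla G(z)$. The vectors $e$
which satisfy \eqref{eq:concave} form a nonempty open cone in $e_0^\perp$. Hence
there is a basis $e_1,\dots,e_{m-1}$ of $e_0^\perp$ which consists of unit
vectors in this cone. For $i\ge1$, consider the layer
\[
(x,y)\longmapsto h\bigl(\sigma(z+xe_i+ye_0)\bigr).
\]
In its plane, the set $\{G>0\}$ is given near the origin by
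$y>-k_ix^2+O(x^3)$ with $k_i>0$, so that it locally contains
$\{y>-\frac12k_ix^2\}$. By Definition~\ref{def:support}, i), the Hessian
determinant of the layer is bounded near the origin.
Proposition~\ref{prop:concave} shows that $\langle X,e_0\rangle$ and
$\langle X,e_i\rangle$ are bounded along the segment $\sigma(z+te_0)$ as
$t\searrow0$.

This segment is common to all $m-1$ layers. Therefore, the whole vector $X$ is
bounded on it and, by Definition~\ref{def:support}, ii), the segment converges to
a point $w\in W$. Let $\sigma'$ be the section through $w$ over a neighbourhood
$U'\subset U$ of $z$ for which $U'\cap\{G>0\}$ is connected. The sections
$\sigma$ and $\sigma'$ agree at $z+te_0$ for small $t>0$, and hence on all of
$U'\cap\{G>0\}$.
\end{proof}

\paragraph{Moving a segment inside a hyperboloid.}
A solid one-sheeted hyperboloid of revolution has a concave direction at every
point of its boundary. If we enclose a segment in a thin solid of this kind, then
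Lemma~\ref{lem:extension} shows that nothing can obstruct its motion. This is a
real version of the continuity principle of Hartogs.

\begin{proposition}
Let $a\in W$, and let $B\subset W$ be an open set which $N$ maps
diffeomorphically onto a ball not containing $N(a)$. Suppose that all straight
segments from $N(a)$ to $N(B)$ lie in $O$. If $a$ is joined by a segment to one
point of $B$, then it is joined by a segment to every point of $B$.
\label{prop:segments}
\end{proposition}

\begin{proof}
Let $b_s$, $0\le s\le1$, be a path in $B$ such that $a$ is joined to $b_0$. Choose
affine automorphisms $L_s$ of $\R^m=\R\times\R^{m-1}$, depending continuously on
$s$, with
\[
L_s(-1,0)=N(a),\qquad L_s(1,0)=N(b_s).
\]
Let $\sigma_-$ be the section through $a$ over a small ball, and let $\sigma_+$ be
the inverse of $N|_B$. Put
\[
T=\bigl\{(t,v): |t|\le1,\ |v|\le\epsilon\sqrt{1+t^2}\bigr\},\qquad
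T_\pm=T\cap\{\pm t\ge1-\delta\}.
\]
We choose $\delta,\epsilon>0$ so small that, for all $s$, the set $L_s(T)$ lies in
$O$ and $L_s(T_\pm)$ lies in the domain of $\sigma_\pm$. We also require that the
segment from $a$ to $b_0$ extend to a section over $L_0(T)$.

Call $s$ \emph{admissible} if there is a section over $L_s(T)$ which agrees with
$\sigma_\pm$ on $L_s(T_\pm)$. By connectedness, agreement at one point of each of
these two sets is sufficient. Thus, $0$ is admissible. Since a section over a
compact set extends to a neighbourhood, the admissible parameters form an open
subset of $[0,1]$.

Let $s$ be a limit of admissible parameters $s_k$. Fix points
$z_\pm\in\interior T_\pm$, and exhaust $\interior T$ by an increasing sequence of
compact connected sets $K_j$ containing them. For fixed $j$ and large $k$, we
have
\[
L_s(K_j)\subset L_{s_k}(T),\qquad L_s(z_\pm)\in L_{s_k}(T_\pm).
\]
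Hence there is a section over $L_s(K_j)$ which agrees with $\sigma_\pm$ at
$L_s(z_\pm)$. By uniqueness, these sections combine to a section $\sigma$ over
$L_s(\interior T)$, which agrees with $\sigma_\pm$ on
$L_s(T_\pm\cap\interior T)$.

In particular, $\sigma$ has a limit at every boundary point of $L_s(T)$ with
$|t|>1-\delta$. Near any other boundary point $(t,v)$, the interior of $T$ is given
by $G=\epsilon\sqrt{1+t^2}-|v|>0$. The tangent vector of the meridian,
\[
e=\Bigl(1,\ \frac{\epsilon t}{\sqrt{1+t^2}}\,\frac{v}{|v|}\Bigr),
\]
satisfies $dG(e)=0$ and $D^2G(e,e)=\epsilon(1+t^2)^{-3/2}>0$. Condition
\eqref{eq:concave} is invariant under affine maps, so that
Lemma~\ref{lem:extension} provides a limit at these points as well. Thus,
$\sigma$ extends to a section over $L_s(T)$, and $s$ is admissible.

It follows that $1$ is admissible. The axis of $T$ then gives a segment from $a$
to $b_1$.
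\end{proof}

Before turning to hypersurfaces, we record a consequence for gradient maps.
For $n=2$ and negative Hessian determinant, it is due to Efimov
\cite{Efimov68}.

\begin{corollary}
Let $u:\R^n\to\R$, $n\ge2$, be smooth, and suppose that the eigenvalues of its
Hessian satisfy \eqref{eq:operator}. Then $\nabla u$ is a diffeomorphism onto a
convex open set.
\label{cor:gradient}
\end{corollary}

\begin{proof}
As in Lemma~\ref{lem:structure}, the data $W=\R^n$, $N=\nabla u$, $X=\mathrm{id}$
and $h=\langle X,N\rangle-u$ form a support structure over $\R^n$. For $a\in W$,
the complement $W_a$ of the closed discrete set $N^{-1}(N(a))$ is connected. The
points of $W_a$ which are joined to $a$ by a segment form a nonempty subset,
which is open and closed by Proposition~\ref{prop:segments}. Hence all points of
$W_a$ are joined to $a$. This shows that $N(W)$ is convex and, by uniqueness of
lifts, that $N$ is injective on $W_a$. Any two points of $W$ lie in a common
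$W_a$, so that $N$ is injective.
\end{proof}

\subsection{Hypersurfaces with uniformly invertible curvature operator}

For a hypersurface, the same argument applies with a minor change that is
caused by the missing origin.

\begin{theorem}
Let $f:M^n\to\R^{n+1}$, $n\ge2$, be properly immersed or, more generally,
spherically proper. If $|\lambda_i\lambda_j|\ge c>0$ on $M$ for all $i\ne j$, then
$M$ is compact and all principal curvatures have the same sign. Consequently, $f$
embeds $M$ as the boundary of a convex body.
\label{thm:operator}
\end{theorem}

\begin{proof}
It suffices to prove that $M$ is compact. Indeed, the principal curvatures then
have a common sign at a point of maximal distance from the origin. As they never
vanish, the second fundamental form is definite everywhere, and the last
assertion is Hadamard's theorem on ovaloids. We may therefore pass to the
orientable cover and use the support structure of Lemma~\ref{lem:structure}.

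For $a\in W$, let $W_a$ be the complement of $N^{-1}(\R N(a))$. It is connected,
since a closed 1-dimensional submanifold has been removed from a manifold of
dimension $n+1\ge3$. No straight segment from $N(a)$ to a point of $N(W_a)$ passes
through $0$. Hence, as in the proof of Corollary~\ref{cor:gradient}, every point of
$W_a$ is joined to $a$ by a segment, and $N$ is injective. Thus, $\nu$ is
injective. Moreover, the open cone $\mathcal C=N(W)$ contains the sum of any two
of its elements which are linearly independent.

Suppose that $\mathcal C$ contains two opposite vectors $\pm z$. For $v\notin\R z$
and small $\epsilon>0$, it then contains $(z+\epsilon v)+(-z)=\epsilon v$. Hence
$\mathcal C=\R^{n+1}\setminus\{0\}$, the Gauss map is a diffeomorphism onto $S^n$,
and $M$ is compact.

It remains to exclude the other case, in which $\mathcal C$ is an open convex cone
not containing $0$. After a rotation, we then have $\nu_{n+1}>0$ on $M$. The
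product of all inequalities \eqref{eq:operator} is equivalent to
$|\lambda_1\cdots\lambda_n|\ge c^{n/2}$. Since $\nu$ is injective, we obtain
\begin{equation}
\vol M\le c^{-n/2}\vol S^n<\infty .
\label{eq:volume}
\end{equation}
On the other hand, $(f_1,\dots,f_n):M\to\R^n$ is a local diffeomorphism.
Accordingly, $\pi=(f_1,\dots,f_{n-1})$ is a 1-Lipschitz submersion, and $f_n$ has no
critical point on its fibres. Every component of a fibre is therefore a
noncompact curve which is closed as a subset of $M$. By completeness, it has
infinite length. The set $\pi(M)$ is open, so that the coarea formula gives
\[
\vol M\ge\int_{\pi(M)}\operatorname{length}\bigl(\pi^{-1}(z)\bigr)\,dz=\infty .
\]
This contradicts \eqref{eq:volume}.
\end{proof}

\subsection{Negative Ricci curvature in dimension four}

Theorem~\ref{thm:operator} covers exactly the case which is not accessible to the
following result.

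\begin{theorem}[Principal curvature theorem of Smyth and Xavier]
If both positive and negative principal curvatures occur on a complete oriented
hypersurface of $\R^{n+1}$, then the infimum of the positive ones and the supremum
of the negative ones are both zero.
\label{thm:sx}
\end{theorem}

A proof of Theorem~\ref{thm:sx} is given in \cite{SmythXavier}. We are now in a
position to establish the main result.

\begin{theorem}
There is no properly immersed hypersurface $M^4\to\R^5$ with $\Ric\le-c<0$. More
generally, there is no spherically proper one.
\label{thm:ricci}
\end{theorem}

\begin{proof}
Suppose that there is such a hypersurface. We may assume that it is oriented.
By \eqref{eq:gauss},
\begin{equation}
\lambda_i(\lambda_i-H)\ge c,\qquad i=1,\dots,4.
\label{eq:eigen}
\end{equation}
No $\lambda_i$ vanishes, so that the number of positive principal curvatures is
constant. By \eqref{eq:eigen}, both signs occur. If $\lambda_i>0>\lambda_j$, then
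$\lambda_i-H\ge c/\lambda_i$ and $H+|\lambda_j|\ge c/|\lambda_j|$. Adding these
inequalities and dividing by $\lambda_i+|\lambda_j|$, we obtain
\begin{equation}
\lambda_i|\lambda_j|\ge c\qquad\text{whenever }\lambda_i>0>\lambda_j .
\label{eq:mixed}
\end{equation}
Up to a reversal of the normal, there are two cases.

If $\lambda_1,\lambda_2,\lambda_3>0>\lambda_4$, then \eqref{eq:eigen} with $i=1$
gives $|\lambda_4|>\lambda_2$. Together with \eqref{eq:mixed}, this implies that
$|\lambda_4|>\sqrt c$ on $M$, in contradiction to Theorem~\ref{thm:sx}.

If $\lambda_2\ge\lambda_1>0>\lambda_3,\lambda_4$, then \eqref{eq:eigen} with $i=3$
gives $\lambda_1+\lambda_2>|\lambda_4|$. Hence $\lambda_2>\frac12|\lambda_4|$ and, by
\eqref{eq:mixed},
\[
\lambda_1\lambda_2>\tfrac12\lambda_1|\lambda_4|\ge\tfrac12c .
\]
By symmetry, $\lambda_3\lambda_4>\frac12c$. Thus, \eqref{eq:operator} holds with the
constant $\frac12c$. By Theorem~\ref{thm:operator}, all principal curvatures have the
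same sign, which is again a contradiction.
\end{proof}

\subsection{Negative scalar curvature}

We finally show that there is no such theorem for the scalar curvature, even if
the second fundamental form is bounded. This answers the question posed in
\cite{Fontenele}.

\begin{theorem}
For every $n\ge3$, there is a properly embedded hypersurface of $\R^{n+1}$ with
bounded second fundamental form and $\Scal\le-1$.
\label{thm:scalar}
\end{theorem}

\begin{proof}
It suffices to find a compact embedded hypersurface with $\Scal<0$ in the flat
torus $\R^4/2\pi\Z^4$. One then takes a component of its preimage in $\R^4$,
rescales it, and forms the product with $\R^{n-3}$. Put
\[
t_k=\cos x_k\quad(k=1,2,3),\qquad t_4=\tfrac54\cos x_4,\qquad
F=\sum_kt_k,\qquad s=\sum_kt_k^2 .
\]
The critical values $\pm1\pm1\pm1\pm\frac54$ of $F$ are nonzero, so that
$\Sigma=F^{-1}(0)$ is smooth. The Hessian of $F$ is diagonal with entries $-t_k$.
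On $\Sigma$, the Gauss equation therefore gives
\begin{equation}
|\nabla F|^4\Scal=2\sum_kF_{x_k}^2\sum_{\substack{i<j\\ i,j\ne k}}t_it_j
=\sum_kF_{x_k}^2\,(2t_k^2-s).
\label{eq:scal}
\end{equation}
Here, $F_{x_k}^2=1-t_k^2$ for $k\le3$, and $F_{x_4}^2=1-t_4^2+\frac9{16}$. By the
Cauchy--Schwarz inequality, $\sum t_k^4\ge\frac14s^2$, and $t_4^2\le\frac34s$ on
$\Sigma$. Hence \eqref{eq:scal} equals
\[
-2s+s^2-2\sum_kt_k^4+\tfrac9{16}(2t_4^2-s)\le-\tfrac12s\bigl(\tfrac{55}{16}-s\bigr).
\]
If $s\ge\frac{55}{16}$, then $2t_k^2\le\frac{50}{16}<s$ for all $k$, and
\eqref{eq:scal} is negative as well. Thus, $\Scal<0$ except at the finitely many
points where $s=0$.

At such a point, the second fundamental form vanishes. We write $\Sigma$ locally as
the graph of a function $u(w)=O(|w|^3)$ over its tangent space $\R^3$, so that
$D^2u=S(w)+O(|w|^2)$ with $S$ linear. Consider the quadratic form
\[
\Phi(A)=(\tr A)^2-\tr A^2
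\]
on the 6-dimensional space of symmetric $3\times3$ matrices. It has one positive
and five negative squares. We have $\Scal=\Phi(S(w))+O(|w|^3)$. Since the $t_k$ are
local coordinates on $\R^4$, the function $s$ is comparable to $|w|^2$, and the
above estimate shows that $\Phi\circ S$ is negative definite. Hence there is a
matrix $A_0$ with $\Phi(A_0)<0$ which is $\Phi$-orthogonal to the 3-dimensional
image of $S$. The graph of $u+\frac12\epsilon\langle A_0w,w\rangle$ has scalar
curvature
\[
\Phi(S(w))+\epsilon^2\Phi(A_0)+O\bigl((|w|+\epsilon)^3\bigr).
\]
For a suitable $r>0$, this is negative whenever $|w|\le r$ and $0<\epsilon\le r$.
We multiply the added term by a fixed cut-off function which equals one for
$|w|\le\frac12r$ and is supported in $|w|<r$. On the compact set
$\frac12r\le|w|\le r$, the scalar curvature of $\Sigma$ is negative, and it remains
so for small $\epsilon$. Performing this modification at each point with $s=0$, we
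obtain the required hypersurface.
\end{proof}

\section{Perspectives}
\label{sec:perspectives}

By Theorem~\ref{thm:ricci}, a complete hypersurface of $\R^5$ with
$\Ric\le-c<0$ would have to contain a divergent curve which stays in a bounded set
and has a spherical image of finite length. To exclude it by the present method,
one would need a curve of finite length, rather than a bounded one, in the proof
of Lemma~\ref{lem:extension}. For surfaces, this is what Efimov's lemma provides.
In higher dimensions, nondegeneracy and the bound on the layers are not
sufficient. To see this, use cylindrical coordinates in $\R^3$ with radius $1+s$ and
height $z$, and consider
\[
h=\tfrac12s^2+\tfrac1{10}e^zs^3\sin(1/s),\qquad 0<s<s_0,\quad|z|<1 .
\]
For small $s_0$, the angular eigenvalue $h_s/(1+s)$ of the Hessian is comparable to
$s$. The complementary block has entries $O(1/s)$ and determinant
$-e^{2z}s^2/100+O(s^3)$. Thus, the Hessian is nondegenerate and its $2\times2$ minors
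are bounded. At $s=1/(j\pi)$, however, the distance of $\nabla h$ from the axis is
$s(1-(-1)^je^z/10)$. Hence $\nabla h$ maps every curve on which $s\to0$ to a curve of
infinite length, although the boundary $s=0$ has a concave direction. A proof
along these lines for all complete immersions must therefore use more of
\eqref{eq:ricci} than its consequence \eqref{eq:operator}.

For $n\ge5$, inequality \eqref{eq:mixed} remains valid, but two principal curvatures
of the same sign may be small simultaneously. By Theorem~\ref{thm:operator}, on any
properly immersed hypersurface satisfying \eqref{eq:ricci}, the product of two such
curvatures must come arbitrarily close to zero. The Hessian determinants of the
layers are then bounded only from below. This is enough for
Lemma~\ref{lem:sweep}, but not for the choice of the level curve in
Lemma~\ref{lem:square}. Whether the problem of Reilly and Yau has the same answer in
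these dimensions remains open.

\begin{thebibliography}{GMT15}

\bibitem[Che65]{Chern}
S.-S. Chern, \emph{On the curvatures of a piece of hypersurface in Euclidean
space}, Abh. Math. Sem. Univ. Hamburg \textbf{29} (1965), 77--91.

\bibitem[Efi64]{Efimov64}
N.~V. Efimov, \emph{Generation of singularities on surfaces of negative
curvature}, Mat. Sb. \textbf{64(106)} (1964), 286--320.

\bibitem[Efi68]{Efimov68}
N.~V. Efimov, \emph{Differential criteria for homeomorphism of certain mappings
with application to the theory of surfaces}, Mat. Sb. \textbf{76(118)} (1968),
499--512.

\bibitem[Fon10]{Fontenele}
F.~Fontenele, \emph{Heinz type estimates for graphs in Euclidean space}, Proc.
Amer. Math. Soc. \textbf{138} (2010), 4469--4478; arXiv:0904.0990.

\bibitem[GMT15]{GMT}
J.~A. G\'alvez, A.~Mart\'{\i}nez, and J.~L. Teruel, \emph{Complete surfaces with
ends of non positive curvature}, Adv. Math. \textbf{281} (2015), 1202--1215;
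arXiv:1405.0851.

\bibitem[HVS13]{HVS}
E.~Huhnen-Venedey and W.~K. Schief, \emph{On Weingarten transformations of
hyperbolic nets}, arXiv:1305.4783 (2013).

\bibitem[KM72]{KlotzMilnor}
T.~Klotz Milnor, \emph{Efimov's theorem about complete immersed surfaces of
negative curvature}, Adv. Math. \textbf{8} (1972), 474--543.

\bibitem[Men14]{Mendonca}
S.~Mendon\c{c}a, \emph{Complete negatively curved immersed ends in $\R^3$},
arXiv:1405.1280 (2014).

\bibitem[Oka89]{Okayasu}
T.~Okayasu, \emph{$O(2)\times O(2)$-invariant hypersurfaces with constant negative
scalar curvature in $E^4$}, Proc. Amer. Math. Soc. \textbf{107} (1989), 1045--1050.

\bibitem[SX87]{SmythXavier}
B.~Smyth and F.~Xavier, \emph{Efimov's theorem in dimension greater than two},
Invent. Math. \textbf{90} (1987), 443--450.

\bibitem[Yau82]{Yau}
S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math.
Stud., vol.~102, Princeton Univ. Press, 1982, pp.~669--706.

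\end{thebibliography}

\end{document}
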